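\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\def\BB{{\mathbb B}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\G{{\Gamma}}
\def\bs{\backslash}
\def\Acal{{\mathcal A}}
\def\Lcal{{\mathcal L}}
\def\Mcal{{\mathcal M}}
\def\Ncal{{\mathcal N}}
\def\Qcal{{\mathcal Q}}
\def\Scal{{\mathcal S}}
\newcommand\Br{\operatorname{Br}}
\newcommand\GL{\operatorname{GL}}
\newcommand\PU{\operatorname{PU}}
\newcommand\Sym{\operatorname{Sym}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[An epimorphism of complex hyperbolic lattices]{Gerbaldi conics and an epimorphism of complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

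\subjclass[2020]{22E40, 14D07, 32H02}
\keywords{Ball quotient, period map, Valentiner group, non-arithmetic lattice}

\begin{document}

\begin{abstract}
We show that a holomorphic map between compact ball quotients of dimension at least two can raise the dimension and yet be surjective on fundamental groups. Our example is an immersion of a non-arithmetic surface in an arithmetic fourfold. It comes from the periods of the tenfold cyclic covers of the line whose branch points are the cubes of six quadratic forms attached to the Valentiner group. The immersion is not an embedding.
\end{abstract}

\maketitle

\section{Introduction}
A nonconstant holomorphic map between compact ball quotients is determined by its effect on fundamental groups, and when the source has dimension at least two, very few homomorphisms are known to arise in this way. Besides the totally geodesic maps and the fibrations over curves, there are the maps between surfaces studied by Mostow \cite{mostow80} and Toledo \cite{toledo}, and Deraux's map from a threefold onto a surface \cite{deraux1}. These give interesting epimorphisms between lattices, but none of them raises the dimension.

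For maps that do raise the dimension, the known results point towards rigidity. Siu \cite{siu} asked whether a holomorphic embedding of a compact quotient of $\BB^m$, $m\ge 2$, in one of $\BB^n$ is always totally geodesic. Cao and Mok \cite{caomok} proved this for $n<2m$, even for immersions. Without a bound on $n$, the same conclusion was reached by Baldi, Miller, Stover and Ullmo \cite{bmsu} for immersions that respect sufficiently many totally geodesic subspaces, and by Du \cite{du} for those whose normal bundle is a sum of line bundles.

Two much weaker properties of a totally geodesic map with $m<n$ might be expected to hold in general. The first is that the image of the fundamental group has infinite index. The second is that the source is arithmetic if the target is. (A non-arithmetic ball quotient does map to an arithmetic quotient by a modular embedding, but the domain that then appears is a product; see \cite{bu}.) We show that both properties fail already for $(m,n)=(2,4)$: \emph{there is a holomorphic immersion of a smooth compact non-arithmetic quotient of $\BB^2$ in a smooth compact arithmetic quotient of $\BB^4$ which is surjective on fundamental groups}. This immersion is not injective, so that Siu's question on embeddings is not answered here.

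The two orbifolds involved are known. The fourfold is one of Mostow's \cite{mostow86}. The surface is attached to the line configuration of the Valentiner group by the methods of Barthel--Hirzebruch--H\"ofer \cite{bhh} and Couwenberg--Heckman--Looijenga \cite{chl}, and its lattice is among the non-arithmetic ones of Deraux--Parker--Paupert \cite{dpp} (see also \cite{deraux2}). What is new is that the classical sextic resolvent of the Valentiner group, formed with the six conics of Gerbaldi \cite{gerbaldi}, relates the two. The facts we need about the surface follow quickly from the construction, and so we include their proofs.
\\

Section 2 recalls Mostow's theorem and describes the local structure of his fourfold. In Section 3 we study the resolvent. We determine where its roots collide, show that it has maximal rank away from finitely many points, and compute enough of its braid monodromy to obtain all of Mostow's lattice. Section 4 shows that the associated period map is an immersion of orbifolds. The main theorems are in \S 5.

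\section{Six points on the affine line}

Throughout, $a\doteq b$ means that $a/b$ is a unit: a nonzero constant if we deal with polynomials, and an invertible germ if we work near a point.

\subsection*{Charts}
Let $M$ be a normal complex variety each of whose prime divisors has been given a positive integer as \emph{weight}, almost all weights being $1$. A \emph{chart} at $x\in M$ is a finite surjective map of germs $(U,o)\to (M,x)$, with $U$ smooth, whose ramification index along any prime divisor of $U$ is the weight of the image of that divisor.

\begin{lemma}\label{lemma:chart}
Any two charts at $x$ are isomorphic over $(M,x)$.
\end{lemma}
\begin{proof}
Normalize a component of maximal dimension of their fiber product. Over a general point of a prime divisor of $M$ both charts are transversally given by $t\mapsto t^m$, with the same $m$. So the germ we obtain is unramified in codimension one over either chart. By purity of the branch locus, both projections are isomorphisms.
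\end{proof}

\subsection*{Mostow's fourfold}
Consider the tuples $(z_1,\dots ,z_6)\in(\PP^1)^6$ of which at most three terms coincide and at most two equal $\infty$. Let $\Qcal$ be their orbit space under the affine group. If we give each $z_i$ the mass $3/10$ and add $\infty$ as a seventh point of mass $1/5$, then these are precisely the stable configurations. No subset has mass $1$, and so $\Qcal$ is a smooth projective fourfold. The locus where all $z_i$ are finite is open in $\PP(\CC^6/\CC(1,\dots ,1))$. We put $\Mcal:=\Qcal/\Scal_6$. We give the image of the divisors $z_i=z_j$ weight $5$ and the image of the divisors $z_i=\infty$ weight $2$.

When the $z_i$ are finite and distinct, the periods of the differential $dZ/W^3$ on the curve $W^{10}=\prod_i(Z-z_i)$ define a multivalued map to the ball $\BB^4$. Its monodromy group $\G\subset\PU(4,1)$ is a quotient of the braid group $\Br_6$ modulo its center. The standard generators $\sigma_1,\dots ,\sigma_5$ have order $5$ in $\G$.

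\begin{theorem}[Mostow \cite{mostow86}; see also \cite{dm}, \cite{thurston}]\label{thm:mostow}
The group $\G$ is a cocompact arithmetic lattice and the period map induces an isomorphism $\Mcal\cong\G\bs\BB^4$. The germs of $\BB^4\to\Mcal$ are charts for the above weights.
\end{theorem}

Indeed, the half-integrality condition holds because $1-\frac{3}{10}-\frac{3}{10}=\frac25$ and $1-\frac3{10}-\frac15=\frac12$. The arithmeticity criterion holds because the conjugate masses $(1,1,1,1,1,1,4)/10$ have sum $1$.

\subsection*{Local models}
A point $x\in\Qcal$ partitions the seven points into \emph{clusters} of coinciding points. Let $\Scal_x\subset\Scal_6$ be the group that preserves each cluster. The only divisors of $\Qcal$ with nontrivial inertia group in $\Scal_6$ are the diagonals $z_i=z_j$, with inertia group generated by $(ij)$. So near $x$, the map $\Qcal/\Scal_x\to\Mcal$ is unramified in codimension one.

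At least two clusters lie in $\CC$. We normalize the configurations near $x$ by placing the barycenters of two such clusters at $0$ and $1$. This identifies the germ of $\Qcal/\Scal_x$ with a product. One factor is smooth and without weighted divisors. We call it the \emph{free factor}; its coordinates are the barycenters of the remaining finite clusters. There is one more factor for each cluster with at least two elements. We list these factors together with a chart, writing $\epsilon_i:=1/z_i$.
\begin{enumerate}
\item[(a)] For a cluster $\{i,j\}$ the coordinate is $(z_i-z_j)^2$, and a chart is given by $(z_i-z_j)^2=u^5$.
\item[(b)] For a cluster $\{i,\infty\}$ the coordinate is $\epsilon_i$, and a chart is given by $\epsilon_i=u^2$.
\item[(c)] For a cluster $\{i,j,k\}$ with barycenter $b$, the coordinates are the coefficients of the cubic $Z^3+pZ+q$ with roots $z_i-b$, $z_j-b$, $z_k-b$. Klein's icosahedral binary forms $g,H,T$ of degree $12,20,30$ are squarefree and pairwise coprime, and can be scaled so that $4H^3+27T^2=g^5$. The Jacobian of $(H,T)$ is then $\doteq g^4$. So $(p,q)=(H,T)$ defines a chart, of degree $600$.
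\item[(d)] For a cluster $\{i,j,\infty\}$ the coordinates are $\epsilon_i+\epsilon_j$ and $(\epsilon_i-\epsilon_j)^2$, and a chart is given by
\[
\epsilon_i+\epsilon_j=2(u^5+v^5),\qquad (\epsilon_i-\epsilon_j)^2=16u^5v^5.
\]
Indeed, $\epsilon_i\epsilon_j=(u^5-v^5)^2$ and the Jacobian is $\doteq u^4v^4(u^5-v^5)$.
\end{enumerate}
Lemma \ref{lemma:chart} and Theorem \ref{thm:mostow} now give:

\begin{corollary}\label{cor:local}
The product of the free factor and of these charts is isomorphic over $\Mcal$ to a germ of $\BB^4$. In particular, $\G$ acts freely over the image of a configuration of seven distinct points with trivial $\Scal_6$-stabilizer.
\end{corollary}

\section{The Gerbaldi conics}

\subsection*{The Valentiner configuration}
Let $G\subset\GL(V)$, $\dim V=3$, be the reflection group numbered $27$ by Shephard and Todd \cite{st}. We use the following classical facts, for which \cite{crass} and \cite{bauer} may also be consulted. We have $G=\{\pm1\}\times G'$, where $G'$ is a perfect central extension of the alternating group $\Acal_6$ by the scalars $\mu_3$. The algebra of invariants is freely generated by forms $f_6,f_{12},f_{30}$ of the indicated degrees. The $45$ reflections of $G$ correspond bijectively to the involutions $s\in\Acal_6$. We write $\ell_s$ for a linear form that defines the mirror of $s$.

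In $\PP(V)$ the mirrors meet in $120$ triple points, $45$ quadruple points and $36$ quintuple points, and nowhere else. The involutions whose mirror passes through a point of multiplicity $m$ are the reflections of a dihedral group of order $2m$. This group is the $\Acal_6$-stabilizer of the point, and it acts on the tangent plane by its reflection representation. Up to renumbering, these involutions are therefore as follows:
\begin{equation}\label{eq:types}
\begin{array}{ll}
\text{triple, first kind:} & (12)(34),\ (12)(45),\ (12)(35);\\
\text{triple, second kind:} & (12)(45),\ (23)(56),\ (13)(46);\\
\text{quadruple:} & (12)(34),\ (14)(23),\ (13)(56),\ (24)(56);\\
\text{quintuple:} & \text{the reflections of a pentagon with vertices } 1,\dots ,5.
\end{array}
\end{equation}
All four occur, since any two mirrors meet.

The stabilizer in $G$ of the letter $i$ is $\mu_6\times\Acal_5$, where $\Acal_5$ acts irreducibly as the icosahedral rotation group. This $\Acal_5$ fixes a quadratic form $Q_i$, and $\mu_6\times\Acal_5$ fixes its cube. We scale the $Q_i$ so that $G$ permutes the sextic forms
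\[
z_i:=Q_i^3,\qquad i=1,\dots ,6,
\]
through $\Acal_6$. The $Q_i$ define the \emph{Gerbaldi conics}. No two of them are proportional. Otherwise all would be, and then the perfect group $G'$ would fix $Q_1$, which $\mu_3$ does not. Since $\Sym^2V^*$ has irreducible constituents of dimension $1$ and $5$ under $\Acal_5$, it follows that the $Q_i$ form a basis of $\Sym^2V^*$.

\begin{lemma}\label{lemma:product}
For $i\neq j$ we have $z_i-z_j\doteq\prod_s\ell_s$, where $s$ runs over the six involutions of $\Acal_6$ that interchange $i$ and $j$.
\end{lemma}
\begin{proof}
The left hand side is a nonzero sextic which changes sign under each of these six reflections.
\end{proof}

So all coincidences among the $z_i$, and their orders, can be read off from \eqref{eq:types}. In particular, the $z_i$ are not all equal at any nonzero vector.

\subsection*{The sextic resolvent}
For $v\in V$ we put
\[
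F_v(Z):=\prod_{i=1}^6\big(Z-z_i(v)\big)=Z^6-e_1Z^5+\cdots -e_5Z+e_6 .
\]
This depends only on the image $\bar v$ of $v$ in $V/G\cong\CC^3$. For reasons of degree, $e_1,\dots ,e_4$ lie in $\CC[f_6,f_{12}]$. So does $e_6$, which is the cube of the invariant $Q_1\cdots Q_6$. Since $f_6$ and $f_{12}$ have a common nonzero zero and the $z_i$ do not, $e_5$ is not in $\CC[f_6,f_{12}]$. We may therefore take $f_{30}=e_5$, and then
\begin{equation}\label{eq:pencil}
F(Z)=P(f_6,f_{12};Z)-f_{30}Z .
\end{equation}
We call the fibers of $(f_6,f_{12}):V/G\to\CC^2$ \emph{vertical lines}. The discriminant $D:=\prod_s\ell_s^2$ has degree $90$. It does not vanish when $f_6=f_{12}=0\neq f_{30}$, because $Z^6-f_{30}Z$ then has distinct roots. Hence $D$ restricts to a cubic polynomial on every vertical line.

Suppose that $r$ is a root of $F_w$ of multiplicity $k\ge2$. Near $(\bar w,r)$ we can write
\[
F\doteq (Z-b)^k+a_2(Z-b)^{k-2}+\cdots +a_k,
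\]
where $b$ and the $a_j$ are holomorphic on $V/G$, with $b(\bar w)=r$ and $a_j(\bar w)=0$. For a tangent vector $\theta$ to $V/G$ at $\bar w$, the polynomial $\theta F$ then satisfies
\begin{equation}\label{eq:jet}
\theta F\equiv h(Z)\sum_{j=2}^k\theta(a_j)(Z-r)^{k-j}\pmod{(Z-r)^{k-1}},
\end{equation}
where $h(r)\neq0$ and $h$ does not depend on $\theta$.

\begin{lemma}\label{lemma:dependent}
Let $w\neq 0$ lie on a mirror. Then either $F_w$ has two multiple roots $r\neq r'$, or it has a root $r$ of multiplicity $5$. In the first case the linear forms $\theta\mapsto(\theta F)(r)$ and $\theta\mapsto(\theta F)(r')$ on the tangent space of $V/G$ at $\bar w$ are dependent. In the second case $\theta\mapsto(\theta F)(r)$ and $\theta\mapsto(\theta F)'(r)$ are dependent.
\end{lemma}
\begin{proof}
If $w$ lies on a single mirror, then $F_w$ has two double roots. For both of them $a_2\doteq D$, and we conclude with \eqref{eq:jet}.

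Let $w$ lie on $m\ge3$ mirrors. The multiple roots then have multiplicities $(3,2)$, $(3,3)$, $(4,2)$ or $(5)$. Local coordinates on $V/G$ are given by a coordinate along $\CC w$ and the dihedral invariants $g_2,g_m$ on the complementary plane. An invariant germ which vanishes to order $\ge3$ along $\CC w$ lies in the ideal $(g_2^2,g_m)$, so that its differential at $\bar w$ is a multiple of $dg_m$. This applies to every $a_j$ with $j\ge3$. By Lemma \ref{lemma:product} it also applies to the $a_2$ of a double root, which vanishes to order $4$ or $6$. So by \eqref{eq:jet}, both linear forms are multiples of $dg_m$.
\end{proof}

\begin{proposition}\label{prop:rank}
The map $\PP(V)\to\PP(\CC^6/\CC(1,\dots ,1))$ defined by the $z_i$ is an immersion at every point that lies on at most one mirror.
\end{proposition}
\begin{proof}
Let $v$ represent such a point. In view of Euler's identity, we must show that if $\xi\in V$ is such that the six derivatives $d_vz_i(\xi)$ have a common value $c$, then $\xi=0$.

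We first prove that $c=0$. This is clear if some $Q_i(v)$ is zero. So assume that $e_6(v)\neq0$. Then the vertical line through $\bar v$ avoids the origin. If $D(v)=0$, then this zero is simple on the vertical line: apply \eqref{eq:jet} to $\theta=\partial/\partial f_{30}$, for which $\theta F=-Z$, and to a double root, which is nonzero. So in any case the vertical line contains a zero $\bar w\neq\bar v$ of $D$. We have $F_w=F_v-\lambda Z$ with $\lambda\neq0$.

Regard the image of $\xi$ as a constant vector field $\theta$ on $V/G\cong\CC^3$. By \eqref{eq:pencil}, the polynomial $\theta F$ is the same at $\bar w$ as at $\bar v$, namely
\[
-cF'_v=-cF'_w-c\lambda .
\]
The two linear forms of Lemma \ref{lemma:dependent} therefore take the values $-c\lambda(1,1)$ resp.\ $-c\lambda(1,0)$ on $\theta$. On $\partial/\partial f_{30}$ they take the values $-(r,r')$ resp.\ $-(r,1)$. Since they are dependent, $c=0$.

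It follows that $Q_i(v)^2Q_i(v,\xi)=0$ for all $i$. At most one $Q_i(v)$ is zero, for if $Q_i(v)=Q_j(v)=0$, then $z_i-z_j$ vanishes to order $\ge 3$ at $v$. So five members of the basis $(Q_i)$ annihilate the product $v\xi\in\Sym^2V$. If $\xi\neq0$, then the line spanned by $v\xi$ is stable under a copy of $\Acal_5$. This group then preserves $\CC v+\CC\xi$, which contradicts its irreducibility.
\end{proof}

\subsection*{The braid monodromy}
Let $V^\circ\subset V$ be the complement of the mirrors. The resolvent defines a homomorphism $\pi_1(V^\circ/G)\to\Br_6$.

\begin{lemma}\label{lemma:braids}
For a suitable system of standard generators, the image of this homomorphism contains $\sigma_1\sigma_3$, $\sigma_1\sigma_4$ and $\sigma_2\sigma_5$.
\end{lemma}
\begin{proof}
Let $v$ represent a triple point of the first kind, numbered as in \eqref{eq:types}. Then $z_1-z_2=\prod_{\omega\in\mu_3}(Q_1-\omega Q_2)$ vanishes to order $3$ at $v$. So at least two of these quadratic factors vanish, and $Q_1(v)=Q_2(v)=0$. Hence on the vertical line through $\bar v$, with its coordinate $t=f_{30}$, we have
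\[
F=Z\big(R(Z)-t\big),
\]
where $\bar v$ corresponds to $t=0$. The quintic $R$ has a simple root $0$, a triple root $r$, and one more simple root.

Near $\bar v$, both $(z_1-z_2)^2$ and the discriminant of the cubic with roots $z_3,z_4,z_5$ are $\doteq D$. So $D$ has a double zero at $t=0$ on the vertical line. Its other zero $t_1$ is simple and therefore comes from a point on a single mirror. This means that $R-t_1$ has two double roots, and we have found all four critical points of $R$. The preimage under $R$ of the segment $[0,t_1]$ is then a tree. Its vertices have valences $3,1,1$ over $0$ and $2,2,1$ over $t_1$. It must be a tripod with center $r$ and legs of length $2$, $1$, $2$, and one of the long legs ends at $Z=0$.

Take as base point a $t_*\in(0,t_1)$ close to $0$. The roots of $F$ are then $y_1=0$ and one point on each edge of the tree. Let $y_2,y_3$ be the roots that we meet on the way from $0$ to $r$. Let $y_4$ be the one on the short leg, and let $y_5,y_6$ be those on the third leg, counted from $r$. Join $y_1$ to $y_2$, $y_2$ to $y_3$ and $y_5$ to $y_6$ along the tree. Join $y_3$ to $y_4$ and $y_4$ to $y_5$ along the small oval $|R|=|t_*|$ around $r$. These five arcs make up an embedded path, and we let $\sigma_1,\dots ,\sigma_5$ be the half twists about them.

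The loop that follows the segment and encircles $t_1$ gives $\sigma_2\sigma_5$. Since $z_3-z_4$ and $z_4-z_5$ are coordinates transversal to $\CC v$, there are loops in $V^\circ/G$, close to $\bar v$, which braid $y_3,y_4,y_5$ by $\sigma_3$ and by $\sigma_4$. Along such a loop the discriminant of the cubic winds once around $0$, and hence so does $(z_1-z_2)^2$. These loops thus give $\sigma_1\sigma_3$ and $\sigma_1\sigma_4$.
\end{proof}

\begin{proposition}\label{prop:onto}
The composite $\pi_1(V^\circ/G)\to\Br_6\to\G$ is surjective.
\end{proposition}
\begin{proof}
Place the six points at $1,\dots ,6$ on the real axis. The quotient of $\Br_6$ by its center is the mapping class group of the sphere with these six unordered points and the point $\infty$. Let $B$ be the subgroup generated by
\[
a=\sigma_1\sigma_3,\qquad b=\sigma_1\sigma_4,\qquad c=\sigma_2\sigma_5 .
\]
By the Birman exact sequence \cite{fm}, the kernel of forgetting $\infty$ is the group $\Pi=\pi_1(\PP^1-\{1,\dots ,6\},\infty)$ of point pushes. It is generated by the simple loops $x_i$ that come down to $i$ along the vertical ray above it. Conjugation by $\sigma_i$ fixes $x_j$ for $j\neq i,i+1$, and conjugation by one of $\sigma_i^{\pm1}$ takes $x_i$ to $x_{i+1}$.

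We claim that $\Pi\subset B$. One of $b^{\pm1}ab^{\mp1}$ equals $\sigma_1\tau$, where $\tau$ is the half twist about an arc from $3$ to $5$ in the lower half plane. The arcs of $\sigma_1,\sigma_2,\tau,\sigma_5$ form a chain through $1,2,3,5,6$. So $(\sigma_1\tau\,\sigma_2\sigma_5)^5\in B$ is the Dehn twist about the boundary of a neighborhood of this chain. That curve also bounds a neighborhood of the vertical ray from $4$ to $\infty$, and so the twist is $x_4^{\pm1}$. Conjugating $x_4$ by suitable powers of $a$ and $b$ gives $x_3$ and $x_5$. From these, $c$ gives $x_2$ and $x_6$, and then $a$ gives $x_1$. This proves the claim.

Once $\infty$ is forgotten, a curve around $1,\dots ,4$ is also a curve around $5,6$. Hence $(\sigma_1\sigma_3\sigma_2)^4\equiv\sigma_5^2$ modulo $\Pi$, and
\[
(ac)^4=(\sigma_1\sigma_3\sigma_2)^4\sigma_5^4\equiv\sigma_5^6 \pmod{\Pi}.
\]
So $\sigma_5^6\in B$. Since $\sigma_5^5=1$ in $\G$, the image of $B$ in $\G$ contains $\sigma_5$, and hence $\sigma_2$. It then contains $(cb)\sigma_2(cb)^{-1}=\sigma_1$, and hence $\sigma_3$ and $\sigma_4$.
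\end{proof}

\section{A period map for the Valentiner plane}

\subsection*{The blown-up plane}
Let $S\to\PP(V)$ be the blowup of the quadruple and the quintuple points. Denote by $E_4$ and $E_5$ the two unions of exceptional curves. We continue to call the strict transform of a mirror a mirror. The curves in $S$ with nontrivial inertia group in $\Acal_6$ are the mirrors and the components of $E_4$, and these inertia groups have order $2$. We put $\Ncal:=S/\Acal_6$. We give the image of the mirrors weight $5$, the image of $E_4$ weight $10$, and the image of $E_5$ weight $2$.

When working near a point $[v]\in\PP(V)$, we regard the $z_i$ as functions by restricting them to the affine plane $v+v^\perp$, taken for a $G$-invariant inner product.

\begin{lemma}\label{lemma:extend}
The $z_i$ define an $\Acal_6$-equivariant morphism $\varphi:S\to\Qcal$, which embeds every exceptional curve.
\end{lemma}
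\begin{proof}
Away from the centers of the blowup at most three of the $z_i$ coincide. Consider a center of multiplicity $m\in\{4,5\}$, numbered as in \eqref{eq:types}. Any two of $1,\dots ,m$ are interchanged by exactly one of the $m$ involutions. So the differences of $z_1,\dots ,z_m$ vanish simply at the center, and their linear parts define an injective map from the tangent plane to $\CC^m/\CC(1,\dots ,1)$. A tangent direction lies on at most one mirror, and hence gives a configuration of $m$ points of which no three coincide.

Let $y\in S$ be such a direction. Choose two clusters of this configuration, and let $b_0,b_1$ be the means of the corresponding $z_i$. Then $\eta:=b_1-b_0$ is a local equation at $y$ for the exceptional curve. The normalized positions $(z_i-b_0)/\eta$ are holomorphic at $y$ for $i\le m$. For $i>m$ their inverses
\begin{equation}\label{eq:eps}
\epsilon_i=\frac{\eta}{z_i-b_0}\doteq\eta
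\end{equation}
are holomorphic. So the limiting configuration is stable, with $6-m$ points at $\infty$. On the exceptional curve, $\varphi$ is the projectivization of the above injective linear map.
\end{proof}

Let $\bar\varphi:\Ncal\to\Mcal$ be the induced morphism. Its image meets the locus over which $\G$ acts freely. For if $x$ is the image of a triple point of the first kind, then the finite clusters of $x$ have different sizes. So $\Scal_x$ is the full stabilizer of $x$, and nearby configurations of distinct points have trivial stabilizer.

\subsection*{Local lifts}
The next proposition says that $\bar\varphi$ is an immersion of orbifolds.

\begin{proposition}\label{prop:lift}
Every point of $\Ncal$ has a chart $U\to\Ncal$ whose composite with $\bar\varphi$ lifts to an immersion $U\to\BB^4$.
\end{proposition}
\begin{proof}
Let $y\in S$ and $x=\varphi(y)$. Let $R_y\subset\Acal_6$ be generated by the involutions whose mirror in $S$ contains $y$. Then $R_y\subset\Scal_x$, so that $\varphi$ induces a map of germs $S/R_y\to\Qcal/\Scal_x$. In codimension one, the germ $S/R_y\to\Ncal$ ramifies only along $E_4$, and there with index $2$. So it suffices to find a chart of $S/R_y$ for the weights $5$ on the mirrors, $5$ on $E_4$ and $2$ on $E_5$. By Corollary \ref{cor:local} we may construct its lift factor by factor.

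\emph{Triple points.} Here $R_y\cong\Scal_3$. For a cluster of size three, the differences of the corresponding $z_i$ are local coordinates on $S$. So $S/R_y$ maps isomorphically onto the associated factor of type (c), and this isomorphism matches the weighted divisors. We take for $U$ the chart of one such factor. For a point of the second kind there is another factor of type (c), and Lemma \ref{lemma:chart} provides a lift to its chart. For a point of the first kind there is a factor of type (a). We then have $(z_1-z_2)^2\doteq g^5$ on $U$, and we lift by extracting a fifth root. In both cases one component of the lift is the identity of $U$.

At any other point, let $\alpha,\beta$ be coordinates on $U$, defined as follows.
\begin{itemize}
\item If $y$ lies on a mirror, with anti-invariant local equation $\nu$, we put $\nu^2=\beta^5$.
\item If $y$ lies on $E_4$ resp.\ $E_5$, we put $\eta=\alpha^5$ resp.\ $\eta=\alpha^2$, with $\eta$ as in \eqref{eq:eps}.
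\item If necessary, we complete these by ordinary coordinates on $S/R_y$.
\end{itemize}
This defines a chart with the required weights.

The finite clusters now have size at most two. Those of size two occur precisely when $y$ is on a mirror. For each of them the normalized difference is $\doteq\nu$, by Lemma \ref{lemma:product}. So we can lift to the chart (a), with $u\doteq\beta$.

If $y\in E_5$, there is a cluster $\{6,\infty\}$. By \eqref{eq:eps} we can lift to the chart (b), with $u\doteq\alpha$.

If $y\in E_4$, there is a cluster $\{5,6,\infty\}$. Locally $z_5-z_6\doteq\ell_{(13)(56)}\ell_{(24)(56)}$. This is $\doteq\eta^2\nu^k$, where $k=1$ if $y$ lies on one of these two mirrors and $k=0$ otherwise. So \eqref{eq:eps} gives
\[
\epsilon_5+\epsilon_6\doteq\alpha^5,\qquad (\epsilon_5-\epsilon_6)^2\doteq\alpha^{30}\beta^{5k}.
\]
For a lift to the chart (d), $u^5$ and $v^5$ must be the roots of
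\[
Z^2-\tfrac12(\epsilon_5+\epsilon_6)Z+\tfrac1{16}(\epsilon_5-\epsilon_6)^2 .
\]
After the substitution $Z=\alpha^5Z'$, this equation has two distinct roots at the origin of $U$, one of which is $Z'=0$. So its roots are holomorphic, with $Z\doteq\alpha^5$ for one and $Z\doteq\alpha^{25}\beta^{5k}$ for the other. Both are fifth powers, and we obtain a lift with $u\doteq\alpha$.

It remains to see that the lift is an immersion. If $y$ lies on both a mirror and an exceptional curve, then the lift has components $\doteq\alpha$ and $\doteq\beta$. If $y$ lies on just one such curve, then one component of the lift is a reduced equation for the preimage of that curve in $U$. On this preimage only the component in the free factor varies, and it is an immersion there, by Proposition \ref{prop:rank} for a mirror and by Lemma \ref{lemma:extend} for an exceptional curve. If $y$ lies on none of these curves, then Proposition \ref{prop:rank} applies directly.
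\end{proof}

\section{The epimorphism}

\subsection*{Uniformization of the surface}
Choose a torsion free normal subgroup $\G'\subset\G$ of finite index $d$, and put $X:=\G'\bs\BB^4$. This is a smooth compact arithmetic ball quotient.

\begin{theorem}\label{thm:main}
There is a smooth compact quotient $Y$ of $\BB^2$ and a holomorphic immersion $f:Y\to X$ which is surjective on fundamental groups. More precisely, there is a cocompact lattice $\Lambda\subset\PU(2,1)$ with $\Lambda\bs\BB^2\cong\Ncal$ such that $\bar\varphi$ lifts to a holomorphic immersion $\BB^2\to\BB^4$, equivariant for an epimorphism $\rho:\Lambda\to\G$, and $Y=\rho^{-1}(\G')\bs\BB^2$.
\end{theorem}
\begin{proof}
Let $\Ncal^\circ\subset\Ncal$ be a nonempty smooth Zariski open subset which lies in the image of $V^\circ$ and which $\bar\varphi$ maps to the locus over which $\G$ acts freely. The pull-back of $\BB^4$ to $\Ncal^\circ$ defines a homomorphism $\pi_1(\Ncal^\circ)\to\G$. The preimage of $\Ncal^\circ$ is Zariski open in the smooth variety $V^\circ/G$, so its fundamental group maps onto $\pi_1(V^\circ/G)$. Hence $\pi_1(\Ncal^\circ)\to\G$ is onto by Proposition \ref{prop:onto}. It follows that $Y^\circ:=\Ncal^\circ\times_\Mcal X$ is a connected $\G/\G'$-cover of $\Ncal^\circ$ whose fundamental group maps onto $\G'$.

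Let $Y$ be the normalization of $\Ncal$ in $Y^\circ$. As $X\to\Mcal$ is finite, the projection $Y^\circ\to X$ extends to a $\G/\G'$-equivariant morphism $f:Y\to X$. This morphism is surjective on fundamental groups.

A chart $U$ with its lift, as in Proposition \ref{prop:lift}, defines a finite map of germs $U\to Y$. This map is injective, since its composite with $f$ is an immersion. As $Y$ is normal, it is an isomorphism of germs. The group $\G/\G'$ is transitive on the fibers of $Y\to\Ncal$. We conclude that $Y$ is smooth, that the germs of $Y\to\Ncal$ are charts, and that $f$ is an immersion. The cotangent bundle of $X$ is ample, and so $K_Y$ is ample as well.

We compute the Chern numbers of $Y$. Let $A\subset S$ be the sum of the mirrors and let $L$ be the pull-back of a line. Both $K_Y$ and
\begin{equation}\label{eq:canonical}
K_S+\tfrac35A+\tfrac45E_4+\tfrac12E_5\ \sim_\QQ\ 24L-\tfrac35E_4-\tfrac32E_5
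\end{equation}
are pull-backs of $K_\Ncal+\sum_C(1-1/m_C)C$, where $m_C$ is the weight of the curve $C$. Hence
\[
c_1^2(Y)=\frac d{360}\Big(24^2-45\cdot\frac9{25}-36\cdot\frac94\Big)=\frac{d}{360}\cdot\frac{2394}5 .
\]
For $y\in S$, let $\delta(y)$ be $|R_y|$ divided by the degree of the chart $U\to S/R_y$. Then the image of $y$ in $\Ncal$ has $d\,\delta(y)/360$ times as many preimages in $Y$ as in $S$. Every mirror contains $16$ multiple points, and $e(S)=84$. This gives the following strata, on each of which $\delta$ is constant.
\[
\begin{array}{l|r|c}
\text{stratum of } S & \text{Euler number} & \delta\\ \hline
\text{open stratum} & 432 & 1\\
\text{open part of } A & -630 & 2/5\\
\text{open part of } E_4 & -90 & 1/5\\
\text{open part of } E_5 & -108 & 1/2\\
\text{triple points} & 120 & 1/100\\
A\cap E_4 & 180 & 2/25\\
A\cap E_5 & 180 & 1/5
\end{array}
\]
Therefore
\[
c_2(Y)=\frac d{360}\Big(432-252-18-54+\frac65+\frac{72}5+36\Big)=\frac d{360}\cdot\frac{798}5 .
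\]
So $c_1^2(Y)=3c_2(Y)$. Since $K_Y$ is ample, Yau's theorem \cite{yau} shows that the universal cover of $Y$ is $\BB^2$.

Let $\Lambda\subset\PU(2,1)$ be the group of all lifts to $\BB^2$ of the elements of $\G/\G'$. It is a cocompact lattice with quotient $\Ncal$. A lift $\BB^2\to\BB^4$ of $f$ is equivariant for a homomorphism $\rho:\Lambda\to\G$. This homomorphism restricts to $f_*$ on $\pi_1(Y)$ and induces the identity of $\G/\G'$. So $\rho$ is onto and $\pi_1(Y)=\rho^{-1}(\G')$.
\end{proof}

\begin{corollary}
The image of the immersion $\BB^2\to\BB^4$ is a closed irreducible analytic surface which is invariant under $\G$, and hence comes within a bounded distance of every point of $\BB^4$.
\end{corollary}
\begin{proof}
Since $\rho$ is onto, the image is the full preimage of $\bar\varphi(\Ncal)$. The group $\G$ is cocompact.
\end{proof}

In particular $f$ is not totally geodesic. By the theorem of Cao and Mok, no immersion in a quotient of $\BB^3$ has this property.

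\subsection*{The source is not arithmetic}
The lattice $\Lambda$ is the one that \cite{chl} attaches to $G$ and the order $5$. As we mentioned in the introduction, the following is therefore known \cite{dpp}, \cite{deraux2}. The proof below needs no matrices.

\begin{theorem}\label{thm:nonarith}
The lattice $\Lambda$ is not arithmetic.
\end{theorem}
\begin{proof}
We begin with two observations. First, $\Lambda$ is generated by complex reflections, and these have order dividing $10$. Indeed, the subgroup generated by the reflections defines a connected cover of $\Ncal$ which is unramified outside a finite set. But $\Ncal$ has a Zariski open subset isomorphic to the complement of a finite set in $\CC^2$, with coordinates $f_{12}/f_6^2$ and $f_{30}/f_6^5$. So this cover is trivial.

Second, the stabilizer of a mirror of $\Lambda$ lying over the image of $E_5$ acts on that mirror as the triangle group $(2,5,5)$. Indeed, the dihedral group of order $10$ acts on a component of $E_5$ with three special orbits, whose stabilizers have order $2$, $2$ and $5$. One of the two orbits of size five consists of the points on $A$, and there the chart $\nu^2=\beta^5$ replaces the index $2$ by $5$.

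Now suppose that $\Lambda$ is arithmetic. By the classification of the forms of $\PU(2,1)$, it then lies in the group of $k$-points of the adjoint unitary group of a central simple algebra of degree $3$ over a CM field $K$, where $k$ is the maximal real subfield of $K$. A reflection is represented by a noncentral element with a repeated eigenvalue, so this algebra is a matrix algebra. Every reflection of $\Lambda$ is thus represented by a matrix in $\GL_3(K)$ with eigenvalues $1,1,\zeta$, where $\zeta\in\mu_{10}$. In particular $K$ contains $\mu_5$, and the mirrors are defined over $K$. The stabilizer of a mirror therefore acts on it as an arithmetic Fuchsian group with invariant trace field $k$. For the triangle group $(2,5,5)$ this field is $\QQ(\sqrt5)$ \cite{takeuchi}. So $K=\QQ(\mu_5)$.

Let $\tilde\Lambda\subset\GL_3(K)$ be the group generated by these matrices. It maps onto $\Lambda$ and its determinants lie in $\mu_{10}$. A scalar in $\tilde\Lambda$ is therefore a root of unity in $K$, and so lies in $\mu_{10}$. If $\Lcal$ denotes the tautological line bundle on $\BB^2\subset\PP^2$, it follows that $\Lambda$ acts on $\Lcal^{10}$. The cube of this equivariant bundle is the tenth power of the canonical bundle. A reflection acts trivially on the fibers of $\Lcal$ over its mirror, and so $\Lcal^{10}$ descends to the complement of a finite set in $\Ncal$.

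Pull this bundle back to $\PP(V)$ and extend it across the finitely many missing points. We obtain an $\Acal_6$-equivariant line bundle, whose degree is $10\cdot24/3=80$ by \eqref{eq:canonical}. The resulting action of $G'$ on $\Sym^{80}V^*$ differs from the natural one by a character, and this character is trivial because $G'$ is perfect. But then $\mu_3\subset G'$ acts trivially on forms of degree $80$, which is absurd.
\end{proof}

\begin{remark}
For no choice of $\G'$ is $f$ injective. A general point on the image of the mirrors in $\Ncal$ has $d/5$ preimages in $Y$. Its image in $\Mcal$ has two clusters of type (a), and hence at most $d/25$ preimages in $X$.
\end{remark}

\end{document}
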